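# Selection and Elimination Are as Hard as Decision in Communication Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract**

A *selector* for a Boolean function is given two instances and chooses one that is positive if either is. An *eliminator* is given $k$ instances and has only to name one of the $2^k$ possible answer vectors that is wrong. Ambainis, Buhrman, Gasarch, Kalyanasundaram, and Torenvliet [ABGKT01] conjectured that, in deterministic two-party communication, elimination is essentially as expensive as deciding one instance.

We prove that if a total function on $n$-bit inputs requires $n$ bits of communication, then elimination among $k$ instances requires $n-O(\log 2k)$ bits. This is the conjectured $n-O(1)$ for each fixed $k$. For an arbitrary total function, elimination saves at most $O(\log 2kn)$ bits. We also prove that it never saves more than an absolute constant factor, however large $k$ and $n$ are. In particular, in this model every selector can be replaced by an associative one at a logarithmic additive cost.

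# 1 Introduction

Selman [Sel79] introduced selector functions to study sets for which comparing two candidates is easy even though recognizing one may be hard. Much of the resulting theory concerns the price of turning comparison into recognition. Ko [Ko83] showed that comparisons with linearly many fixed strings suffice, so the P-selective sets can be recognized with quadratic advice. Hemaspaandra, Hempel, and Nickelsen [HHN04] showed that one fixed string suffices when the selector is associative. They asked whether selectors can always be taken to be associative, and whether Ko's linear overhead can always be avoided.

For Turing machines these questions meet familiar obstacles. A negative answer to either would imply $\mathrm{P}\neq\mathrm{NP}$ [HHN04], and no relativizing proof can give subquadratic advice [Ben26]. This paper does not settle them. It answers their counterparts in two-party communication unconditionally, and does so for a task far weaker than selection.

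**Definition 1.1 (see [ABGKT01])** *Let $f:A\times B\to\{0,1\}$, and let $D(f)$ be its deterministic communication complexity. Suppose that Alice holds $x\in A^k$ and Bob holds $y\in B^k$. Write*
$$f^k(x,y)=(f(x_1,y_1),\ldots,f(x_k,y_k)).$$

1. *A $k$-eliminator for $f$ is a protocol that always outputs a vector in $\{0,1\}^k$ different from $f^k(x,y)$. The least cost of a $k$-eliminator is $E_k(f)$.*
2. *A selector for $f$ is a protocol that, for $k=2$, always outputs an $i\in\{1,2\}$ with $f(x_i,y_i)=\max(f(x_1,y_1),f(x_2,y_2))$. The least cost of a selector is $S(f)$.*

Elimination is the two-party form of membership comparability [Ogi95]. It asks for the least possible information about the answers, since any conclusion that is not true of every vector rules out some vector. Solving the first instance shows that $E_k(f)\le D(f)$. Ambainis et al. [ABGKT01], motivated by the direct sum problem, conjectured that one can do essentially no better. We take their *elimination conjecture* in the following form: for each fixed $k$, if $A=B=\{0,1\}^n$ and $D(f)\ge n$, then $E_k(f)\ge n-O(1)$.

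Ambainis et al. proved lower bounds for a number of specific functions. Beimel, Ben Daniel, Kushilevitz, and Weinreb [BBKW14] related randomized elimination to the randomized complexity of one instance. Chattopadhyay et al. [CDKLM17] obtained lower bounds from discrepancy and weak regularity. For a general function, guessing the right one of Ko's comparisons gives nondeterministic protocols, and so by [AUY83] gives $D(f)=O((S(f)+\log n)^2)$. To our knowledge, no linear relationship was known even for selectors.

The closest work is that of Chukhin, Kulikov, Mihajlin, and Smal [CKMS26]. They recently proved that being free to choose which of $k$ distinct instances to solve saves only $O(\log k+\log n)$ bits. In their problem, each leaf of a protocol names an instance and gives its answer. A leaf of an eliminator, or even of a selector, need not determine the answer to any instance.

In this paper we obtain three bounds, for $|A|,|B|\le 2^n$ and all $k\ge1$:
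$$
\begin{aligned}
E_k(f)&\ge n-O(\log 2k) &&\text{if } D(f)\ge n,\\
E_k(f)&\ge D(f)-O(\log 2kn) &&\text{for every } f,\\
E_k(f)&=\Theta(D(f)) &&\text{for every } f.
\end{aligned}
$$
All implied constants are absolute.

Section 3 develops the tools. From [CKMS26] we take the plan of reading a protocol tree as a game, moving through the $k$ positions by a hybrid argument, and then applying minimax and majority amplification. We add an existential projection at the leaves, which makes this plan work when the leaves answer nothing.

Section 4 proves the first two bounds, and with them the elimination conjecture. It also shows that associativity is almost free. Section 5 proves the third bound. There the hybrid's advantage of $1/k$ can be too small to amplify, and a further argument is needed. Section 6 shows that if only Bob must know the eliminated vector, then the first two bounds survive and the third fails completely.

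# 2 Definitions

Logarithms are to base two. Throughout, $A$ and $B$ are finite nonempty sets, $f:A\times B\to\{0,1\}$ is total, and $n$ and $k$ are positive integers. We call the elements of $A$ *rows* and those of $B$ *columns*.

A *protocol* is a binary tree in which each inner node belongs to Alice or to Bob. The owner of a node chooses a child as a function of his or her own input. Each leaf carries an output, and the *cost* of the protocol is the depth of the tree. For a leaf $\ell$, let $X_\ell$ be the set of Alice's inputs that are consistent with her choices on the path to $\ell$, and define $Y_\ell$ in the same way for Bob. The input pairs that reach $\ell$ are exactly those in $X_\ell\times Y_\ell$.

A selector defines a binary operation on $A\times B$, namely the one that returns the chosen instance. We call the selector *associative* if this operation is associative, and we write $S_{\rm assoc}(f)$ for the least cost of an associative selector.

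**Fact 2.1** $E_2(f)\le S(f)\le S_{\rm assoc}(f)\le D(f)$.

For the first inequality, note that choosing instance 1 eliminates the vector $01$ and choosing instance 2 eliminates $10$. For the last, decide the first instance, and choose it exactly if it is positive. Under either bracketing of three arguments, this operation returns the first positive argument, or the last argument if none is positive.

A *monotone formula* is built from variables by AND and OR gates of fan-in two.

**Fact 2.2 ([KW90])** *Let $T$ be a monotone formula of depth $d$. If Alice holds $p$ with $T(p)=1$ and Bob holds $q$ with $T(q)=0$, then with $d$ bits they can find a variable $i$ such that $p_i=1$ and $q_i=0$.*

Indeed, they walk down from the root. At an OR gate Alice picks a child that is true under $p$, and at an AND gate Bob picks a child that is false under $q$.

**Theorem 2.3 ([Val84])** *For $1\le h\le M$, the function "at least $h$ of these $M$ bits are 1" has a monotone formula of depth $O(\log 2M)$.*

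Valiant's theorem is stated for majority, and the other thresholds follow by fixing variables. We also use the minimax theorem for finite zero-sum games and Hoeffding's inequality [Hoe63]. The latter says that the average of $M$ independent bits deviates from its mean by $\varepsilon$ or more, in a specified direction, with probability at most $\exp(-2M\varepsilon^2)$.

# 3 Eliminators and Monotone Formulas

Fix a $k$-eliminator for $f$ of cost $c$. Let $L$ be its set of leaves, let $C=|L|\le 2^c$, and let $o^\ell\in\{0,1\}^k$ be the output at leaf $\ell$. Replace Alice's nodes by OR gates, Bob's nodes by AND gates, and each leaf by its own variable. This gives a monotone formula $T:\{0,1\}^L\to\{0,1\}$ of depth $c$. We write $[\,\cdot\,]$ for the truth value of a statement and $|z|$ for the number of ones in $z$.

**Fact 3.1** *For all $x\in A^k$ and $y\in B^k$,*
$$T\big(([x\in X_\ell])_{\ell\in L}\big)=1\qquad\text{and}\qquad T\big(([y\notin Y_\ell])_{\ell\in L}\big)=0.$$

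**Proof:** Consider the nodes whose paths from the root are consistent with $x$. Such a node has one consistent child if it is an OR gate, and two if it is an AND gate. By induction from the leaves, all these nodes have value 1 under the first assignment. The root is one of them. The second claim is dual. ❑

We now use the same tree on single instances of $f$. For $A'\subseteq A$ and $e\in\{0,1\}$, let
$$\Gamma_e(A')=\{y\in B\mid(\exists x\in A')[f(x,y)=e]\}.$$
A *labeling* $\sigma$ assigns to each leaf $\ell$ a set $A^\sigma_\ell\subseteq A$ and a bit $e^\sigma_\ell$. There are finitely many labelings. For a row $x$ and a column $y$, define $p^\sigma(x),q^\sigma(y)\in\{0,1\}^L$ by
$$p^\sigma_\ell(x)=[x\in A^\sigma_\ell],\qquad q^\sigma_\ell(y)=[y\in\Gamma_{e^\sigma_\ell}(A^\sigma_\ell)].$$
Directly from the definitions,
$$f(x,y)=e^\sigma_\ell\implies p^\sigma_\ell(x)\le q^\sigma_\ell(y).\tag{1}$$

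We say that $\sigma$ *resolves* $(x,y)$ if $T(p^\sigma(x))=1$ and $T(q^\sigma(y))=0$. Once the players agree on a labeling that resolves their input, they can compute $f$ with $c$ more bits. By Fact 2.2 they find a leaf $\ell$ with $p^\sigma_\ell(x)=1$ and $q^\sigma_\ell(y)=0$, and by (1) the answer is $1-e^\sigma_\ell$.

The next proposition supplies the labelings. Its parameter $\lambda$ will be zero in Section 4 and positive in Section 5.

**Proposition 3.2** *Let $0\le\lambda<1/C$ and let $\Psi(z)=T(z)+\lambda|z|$. There is a distribution $\mathcal D$ on labelings such that, for every row $x$ and every column $y$,*
$$\mathbb E_{\sigma\sim\mathcal D}\big[\Psi(p^\sigma(x))-\Psi(q^\sigma(y))\big]\ge\frac{1-\lambda C}{k}.$$

**Proof:** For $0\le j\le k$ we define a vector
$$G^j(y_1,\ldots,y_j,x_{j+1},\ldots,x_k)\in\{0,1\}^L.$$
Its entry at $\ell$ is 1 exactly if there exist $x_1,\ldots,x_j\in A$ such that
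$$(x_1,\ldots,x_k)\in X_\ell\quad\text{and}\quad f(x_i,y_i)=o^\ell_i\ \text{ for all } i\le j.$$

At one end, $G^0_\ell(x)=[x\in X_\ell]$, so $\Psi(G^0(x))\ge1$ by Fact 3.1. At the other end, suppose $G^k_\ell(y)=1$. Then some $x\in X_\ell$ has $f^k(x,y)=o^\ell$. Since the eliminator is correct, $y\notin Y_\ell$. Fact 3.1 and monotonicity therefore give $T(G^k(y))=0$, so $\Psi(G^k(y))\le\lambda C$.

Let $\mu$ and $\nu$ be any distributions on $A$ and $B$. Draw each $x_i$ from $\mu$ and each $y_i$ from $\nu$, all independently. By the two bounds just shown, some $j\ge1$ satisfies
$$\mathbb E\big[\Psi(G^{j-1})-\Psi(G^j)\big]\ge\frac{1-\lambda C}{k}.$$
By averaging, we may fix $y_1,\ldots,y_{j-1}$ and $x_{j+1},\ldots,x_k$ so that this inequality still holds. Now $G^{j-1}$ is a function of $x_j$ alone, and $G^j$ is a function of $y_j$ alone. Define a labeling by
$$A^\sigma_\ell=\{x_j\mid G^{j-1}_\ell=1\},\qquad e^\sigma_\ell=o^\ell_j.$$
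Then $G^{j-1}=p^\sigma(x_j)$. Also, $G^j_\ell=1$ exactly if some row of $A^\sigma_\ell$ has the value $o^\ell_j$ in column $y_j$. That is, $G^j=q^\sigma(y_j)$. Hence
$$\mathbb E_{x\sim\mu}\Psi(p^\sigma(x))-\mathbb E_{y\sim\nu}\Psi(q^\sigma(y))\ge\frac{1-\lambda C}{k}.$$

Consider the game in which one side picks $(x,y)\in A\times B$, the other picks $\sigma$, and the second side receives $\Psi(p^\sigma(x))-\Psi(q^\sigma(y))$. The expected payoff against a distribution on pairs depends only on its two marginals. So we have shown that against every such distribution some labeling earns at least $(1-\lambda C)/k$. The minimax theorem gives $\mathcal D$. ❑

To agree on a labeling, the players use the following amplification. It permits a few exceptional inputs, which is what will give an additive loss independent of $n$ in the elimination conjecture.

**Proposition 3.3** *Let $A'\subseteq A$ and $B'\subseteq B$ be nonempty sets with at most $2^n$ elements each, and let $0<\delta\le1$. Suppose that a distribution $\mathcal D$ on labelings satisfies*
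$$\mathbb E_{\sigma\sim\mathcal D}\big[T(p^\sigma(x))-T(q^\sigma(y))\big]\ge\delta\qquad\text{for all }(x,y)\in A'\times B'.$$
*For every integer $t\ge0$ one can mark at most $2^{n-t}$ rows and columns in total so that the following holds. A protocol of cost $O(\log((t+2)/\delta))$ finds a resolving labeling whenever $x\in A'$ and $y\in B'$ are both unmarked.*

**Proof:** Let $\theta=\min_{x\in A'}\mathbb E\,T(p^\sigma(x))-\delta/2$. Then $0<\theta<1$, and for all $x\in A'$ and $y\in B'$,
$$\mathbb E\,T(p^\sigma(x))\ge\theta+\delta/2,\qquad \mathbb E\,T(q^\sigma(y))\le\theta-\delta/2.$$
Draw $\sigma_1,\ldots,\sigma_M$ independently from $\mathcal D$, where $M=\lceil2(t+1)/\delta^2\rceil$. Mark $x$ if $\sum_iT(p^{\sigma_i}(x))<\theta M$, and mark $y$ if $\sum_iT(q^{\sigma_i}(y))\ge\theta M$.

Each row or column is marked with probability at most $\exp(-M\delta^2/2)\le2^{-t-1}$. So some sample marks at most $2\cdot2^n\cdot2^{-t-1}=2^{n-t}$ of them. Build that sample into the protocol.

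On unmarked inputs, the threshold function with $h=\lceil\theta M\rceil$ accepts Alice's bits $T(p^{\sigma_i}(x))$ and rejects Bob's bits $T(q^{\sigma_i}(y))$. By Theorem 2.3 and Fact 2.2, with $O(\log 2M)$ bits they find an $i$ at which her bit is 1 and his is 0. The labeling $\sigma_i$ resolves $(x,y)$. ❑

# 4 Elimination Saves Only Logarithmically Many Bits

**Theorem 4.1** *Let $|A|,|B|\le2^n$ and let $c=E_k(f)$. Then*
$$D(f)\le c+O\big(\log k+\log(n+3-c)\big).$$

**Proof:** Note that $c\le D(f)\le n+1$, so $n+3-c\ge2$. Apply Proposition 3.2, with $\lambda=0$, to an eliminator of cost $c$. Then apply Proposition 3.3 to $A\times B$ with $\delta=1/k$ and $t=\max(n-c,0)$. At most $2^c$ rows and columns are marked, and $t+2\le n+3-c$.

Each player first says whether his or her input is marked. If one is, its holder names it with $c$ bits, and the other player announces the answer. If neither is, they find a resolving labeling with $O(\log(k(t+2)))$ bits and finish with $c$ more. ❑

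The elimination conjecture is part 2 of the following corollary.

**Corollary 4.2** *Let $|A|,|B|\le2^n$.*

1. $E_k(f)\ge D(f)-O(\log 2kn)$.
2. *If $D(f)\ge n$, then $E_k(f)\ge n-O(\log 2k)$.*

**Proof:** Part 1 is immediate. For part 2, let $\Delta=n-E_k(f)$, which we may assume is nonnegative. Theorem 4.1 gives $\Delta\le K\log k+K\log(\Delta+3)$ for an absolute constant $K$. Since $K\log(\Delta+3)\le\Delta/2+O(1)$, it follows that $\Delta\le2K\log k+O(1)$. ❑

Together with Fact 2.1, this answers the two-party versions of the questions of [HHN04]. Deciding an instance costs about as much as a single comparison, and requiring associativity costs almost nothing.

**Corollary 4.3** *If $|A|,|B|\le2^n$, then*
$$S(f)\le S_{\rm assoc}(f)\le D(f)\le S(f)+O(\log 2n).$$
*If also $D(f)\ge n$, then the three quantities differ by $O(1)$.*

# 5 No Number of Instances Saves More Than a Constant Factor

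Theorem 4.1 says nothing once $\log k$ is comparable to $D(f)$. In the choice problem of [CKMS26] this causes no trouble, because a protocol of cost $c$ can name at most $2^c$ instances. An eliminator has no such limit, since each leaf speaks of all $k$ instances at once. Nonetheless, the following holds.

**Theorem 5.1** *There is an absolute constant $K$ such that, for every $f$ and every $k$,*
$$E_k(f)\le D(f)\le K\cdot E_k(f).$$

We first show that a cheap eliminator limits the order-like structure in $f$. A sequence $(a_0,b_0),\ldots,(a_{s-1},b_{s-1})$ in $A\times B$ is *triangular* if, for some bit $e$,
$$f(a_j,b_j)=e\ \text{ for all } j,\qquad f(a_j,b_i)=1-e\ \text{ for all } i<j.$$
Let $\tau(f)\ge1$ be the greatest length of a triangular sequence. Reversing such a sequence shows that $\tau$ is unchanged when the roles of rows and columns are exchanged.

**Proposition 5.2** *If, for some $k$, $f$ has a $k$-eliminator with $C$ leaves, then $\tau(f)\le C^2$.*

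**Proof:** Suppose that $(a_0,b_0),\ldots,(a_{C^2},b_{C^2})$ is triangular with diagonal value $e$. For $z\in\{0,\ldots,C\}^L$ and $1\le i\le k$, let
$$h_i(z)=\sum_{\ell\,:\,o^\ell_i\ne e}z_\ell .$$
Then $0\le h_i(z)\le C^2$. Define inputs $x(z)\in A^k$ and $y(z)\in B^k$ by $x(z)_i=a_{h_i(z)}$ and $y(z)_i=b_{h_i(z)}$.

Some leaf $\ell$ is reached by $(x(z),y(z))$ for at least $(C+1)^C/C>(C+1)^{C-1}$ vectors $z$. Two of these vectors, say $z$ and $z'$ with $z_\ell>z'_\ell$, agree outside coordinate $\ell$. The pair $(x(z),y(z'))$ also reaches $\ell$.

If $o^\ell_i=e$, then $h_i(z)=h_i(z')$, so the $i$th instance of this pair has value $e$. If $o^\ell_i\neq e$, then $h_i(z)>h_i(z')$, so it has value $1-e$. Thus $f^k(x(z),y(z'))=o^\ell$, which contradicts the correctness of the eliminator. ❑

Part 1 of the next proposition is a standard halving argument. Part 2 will let a player describe an optimal reference column, or row, very cheaply.

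**Proposition 5.3** *The following statements hold, and they also hold with rows and columns exchanged.*

1. *The matrix of $f$ has at most $2^{2\tau(f)}$ distinct rows.*
2. *Fix a bit $e$ and any linear order on the columns. At most $\tau(f)$ columns contain the first $e$-entry of some row.*

**Proof:** For part 1, begin with $R$ distinct rows. While at least two remain, choose a column $b_j$ that is nonconstant on them. Let $e_j$ be its less frequent value on the remaining rows, breaking a tie arbitrarily. Let $a_j$ be a remaining row with that value, and keep only the rows with the other value.

At least half of the rows survive each step, so there are at least $\log R$ steps. We have $f(a_j,b_j)=e_j$ and $f(a_j,b_i)=1-e_i$ for $i<j$. The steps that share the more common value of $e_j$ form a triangular sequence, so $\tau(f)\ge(\log R)/2$.

For part 2, list these columns in increasing order as $b_0,b_1,\ldots$, and let $a_j$ be a row whose first $e$-entry is in column $b_j$. The pairs $(a_j,b_j)$ form a triangular sequence. ❑

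The idea of the main proof is as follows. With $\lambda>0$, Proposition 3.2 makes the advantage of $T$ exceed $\lambda$ times the expected value of $|q^\sigma(y)|-|p^\sigma(x)|$. Both quantities may be extremely small. However, after exchanging references the players either learn the answer or can identify a comparably small set of labelings that carries all of the advantage. Conditioning on that set removes the dependence on $k$.

**Proof of Theorem 5.1:** Only the second inequality needs proof. We may assume that $f$ is not constant. Deleting duplicate rows and columns does not change $D(f)$ and does not increase $E_k(f)$, so we may also assume that there are none.

Take an eliminator of cost $c=E_k(f)$, with $T$, $L$, and $C$ as in Section 3. Every vector is a value of $f^k$, so $c\ge1$. Write $\tau=\tau(f)$. By Propositions 5.2 and 5.3,
$$\tau\le4^c\qquad\text{and}\qquad|A|,|B|\le2^{2\tau}.$$

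Let $\mathcal D$ be given by Proposition 3.2 with $\lambda=1/(2C)$. Give each pair $(\sigma,\ell)$ the weight $\mathcal D(\sigma)$, and let $m(\cdot)$ denote the total weight of a set of pairs. For $e\in\{0,1\}$, define
$$
\begin{aligned}
P_e(x)&=\{(\sigma,\ell)\mid e^\sigma_\ell=e\ \wedge\ p^\sigma_\ell(x)=1\},\\
Q_e(y)&=\{(\sigma,\ell)\mid e^\sigma_\ell=e\ \wedge\ q^\sigma_\ell(y)=1\},\\
g_e(x,y)&=m(Q_e(y))-m(P_e(x)).
\end{aligned}
$$
By (1),
$$f(x,y)=e\implies P_e(x)\subseteq Q_e(y).\tag{2}$$
The expectation of $|q^\sigma(y)|-|p^\sigma(x)|$ is $g_0(x,y)+g_1(x,y)$. So Proposition 3.2 gives, for all $x$ and $y$,
$$\mathbb E_{\sigma\sim\mathcal D}\big[T(p^\sigma(x))-T(q^\sigma(y))\big]>\frac{g_0(x,y)+g_1(x,y)}{2C}.\tag{3}$$
We now give a three-stage protocol for $f$ on input $(x,y)$.

**Stage 1 [Exchanging references]:** Each player says whether his or her row or column is constant. If one is, its holder announces the answer.

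Otherwise they do the following for each $e\in\{0,1\}$. Fix in advance an order on the columns $b$ by nondecreasing $m(Q_e(b))$, and an order on the rows $a$ by nonincreasing $m(P_e(a))$. Alice names the first column $b_e$ with $f(x,b_e)=e$. Bob names the first row $a_e$ with $f(a_e,y)=e$. By part 2 of Proposition 5.3, each of the four names takes at most $\lceil\log\tau\rceil\le2c$ bits.

Both players now know
$$U_e=Q_e(b_e),\qquad V_e=P_e(a_e),\qquad w_e=m(U_e\setminus V_e).$$
By (2),
$$P_e(x)\subseteq U_e\qquad\text{and}\qquad V_e\subseteq Q_e(y).\tag{4}$$
Let $r_e=m(U_e\setminus P_e(x))$, which Alice knows, and let $s_e=m(Q_e(y)\setminus V_e)$, which Bob knows. We claim that
$$f(x,y)=e\implies g_e(x,y)\ge w_e/2.\tag{5}$$

Suppose that $f(x,y)=e$. Then $y$ was a candidate for $b_e$, so $m(U_e)\le m(Q_e(y))$, and hence $r_e\le g_e(x,y)$. Likewise $x$ was a candidate for $a_e$, so $m(V_e)\ge m(P_e(x))$, and hence $s_e\le g_e(x,y)$. Since $P_e(x)\subseteq Q_e(y)$,
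$$U_e\setminus V_e\subseteq(U_e\setminus P_e(x))\cup(Q_e(y)\setminus V_e).$$
Thus $w_e\le r_e+s_e\le2g_e(x,y)$, which proves (5).

**Stage 2 [Testing the gaps]:** For each $e$, using $O(1)$ bits, the players either learn that $f(x,y)=1-e$ or establish that
$$g_e(x,y)\ge w_e/4.\tag{6}$$
Let $d_e=m(V_e)-m(U_e)$. Both players know this number, and $d_e\ge-w_e$. By (4),
$$g_e(x,y)=r_e+s_e+d_e.$$
If $w_e=0$, then (6) follows without communication.

If $w_e>0$, Alice rounds $\min(r_e,2w_e)$ down to a multiple of $w_e/8$ and sends the result $r'_e$. There are 17 possible values. Bob sends $s'_e$, obtained from $s_e$ in the same way. If $r'_e+s'_e+d_e\ge w_e/4$, then (6) holds.

Otherwise, since $d_e\ge-w_e$, both $r'_e$ and $s'_e$ are less than $2w_e$. So neither value was truncated, and each rounding error is less than $w_e/8$. It follows that $g_e(x,y)<w_e/2$. By (5), the players may stop and output $1-e$.

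**Stage 3 [Conditioning]:** Suppose that the protocol has not stopped. Let $A'\times B'$ be the set of all inputs that produce the messages sent so far. Every pair $(x,y)$ in it has the same sets $U_e$ and $V_e$, and satisfies (4) and (6) for both values of $e$. For each labeling $\sigma$, define $u^\sigma,v^\sigma\in\{0,1\}^L$ by
$$u^\sigma_\ell=[(\sigma,\ell)\in U_0\cup U_1],\qquad v^\sigma_\ell=[(\sigma,\ell)\in V_0\cup V_1].$$
Let
$$W=\{\sigma\mid T(u^\sigma)=1\ \wedge\ T(v^\sigma)=0\}.$$
Both players know $W$. It has two useful properties.

First, $W$ has small probability. If $\sigma\in W$, then by monotonicity some leaf $\ell$ has $u^\sigma_\ell=1$ and $v^\sigma_\ell=0$. The pair $(\sigma,\ell)$ then lies in $U_0\setminus V_0$ or in $U_1\setminus V_1$. Hence
$$\mathcal D(W)\le w_0+w_1.\tag{7}$$

Second, no labeling outside $W$ contributes positively to (3). Indeed, (4) says that $p^\sigma(x)\le u^\sigma$ and $v^\sigma\le q^\sigma(y)$ in every coordinate. So for $\sigma\notin W$,
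$$T(p^\sigma(x))\le T(u^\sigma)\le T(v^\sigma)\le T(q^\sigma(y)).$$

Combining this with (3), (6), and (7), we obtain for every $(x,y)\in A'\times B'$ that
$$\sum_{\sigma\in W}\mathcal D(\sigma)\big(T(p^\sigma(x))-T(q^\sigma(y))\big)>\frac{w_0+w_1}{8C}\ge\frac{\mathcal D(W)}{8C}.$$
The left side is therefore positive, so $\mathcal D(W)>0$. Dividing by $\mathcal D(W)$ shows that $\mathcal D$ conditioned on $W$ satisfies the hypothesis of Proposition 3.3 on $A'\times B'$, with $\delta=1/(8C)$.

Apply that proposition with $n=2\tau$ and $t=n+1$, so that nothing is marked. The players find a resolving labeling with $O(\log(2\tau C))=O(c)$ bits, and they compute $f(x,y)$ with $c$ more.

Each of the three stages costs $O(c)$ bits, which completes the proof. ❑

**Corollary 5.6** *For all total Boolean functions $f$ and all $k$, the quantities $E_k(f)$, $S(f)$, $S_{\rm assoc}(f)$, and $D(f)$ are equal up to an absolute constant factor.*

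Since elimination is the weakest nontrivial task, the theorem extends to every other task on the answer vector.

**Corollary 5.7** *Let $R\subseteq\{0,1\}^k\times O$ be a search problem in which no output is valid for all of $\{0,1\}^k$. Every protocol that, on each input $(x,y)$, outputs an $o$ with $(f^k(x,y),o)\in R$ has cost $\Omega(D(f))$.*

**Proof:** Replace each output by a vector for which that output is invalid. The result is a $k$-eliminator of the same cost. ❑

# 6 Must Both Players Know the Eliminated Vector?

So far we have followed the usual convention that the transcript determines the output. Let $E^{\rm Bob}_k(f)$ be the least cost of elimination when Bob alone produces the vector, as a function of the transcript and of his input. For Boolean functions the two conventions differ by at most one bit. For elimination they can differ greatly, since the output is long. The results of Section 4 are unaffected.

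**Theorem 6.1** *Theorem 4.1 and Corollary 4.2 hold with $E^{\rm Bob}_k$ in place of $E_k$.*

**Proof:** Let a labeling consist only of the sets $A^\sigma_\ell$, and redefine
$$q^\sigma_\ell(y)=[y\in\Gamma_0(A^\sigma_\ell)\cap\Gamma_1(A^\sigma_\ell)].$$
If $p^\sigma_\ell(x)=1$ and $q^\sigma_\ell(y)=0$, then column $y$ is constant on the set $A^\sigma_\ell$, which contains $x$. Bob can announce this constant. So a resolving labeling yields $f(x,y)$ with $c+1$ bits.

In the proof of Proposition 3.2, keep $G^0$ and define the later vectors recursively. Let $G^j_\ell=1$ exactly if, for each $e\in\{0,1\}$, some $x_j$ has $G^{j-1}_\ell=1$ and $f(x_j,y_j)=e$. After the other arguments are fixed, we again have $G^{j-1}=p^\sigma(x_j)$ and $G^j=q^\sigma(y_j)$ for the labeling $A^\sigma_\ell=\{x_j\mid G^{j-1}_\ell=1\}$.

By induction on $j$, if $G^j_\ell=1$ then for every $z\in\{0,1\}^j$ there are $x_1,\ldots,x_j$ with $(x_1,\ldots,x_k)\in X_\ell$ and $f(x_i,y_i)=z_i$ for all $i\le j$. So if $G^k_\ell(y)=1$, then $f^k(x,y)$ takes all $2^k$ values as $x$ ranges over $X_\ell$. Bob would then have no correct output at $\ell$, so $y\notin Y_\ell$.

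These are the only properties of the vectors $G^j$ that Proposition 3.2 uses. The proofs of Proposition 3.3, Theorem 4.1, and Corollary 4.2 now apply with one extra bit. ❑

In contrast, Theorem 5.1 fails badly. Let $\mathrm{EQ}_n$ be the equality function on $n$-bit strings, for which $D(\mathrm{EQ}_n)\ge n$.

**Theorem 6.2** *For every $n$ and all sufficiently large $k$, $E^{\rm Bob}_k(\mathrm{EQ}_n)\le1$.*

**Proof:** Let $A=\{0,1\}^n$ and $N=2^n$. A *line* in $A^k$ is obtained by fixing all coordinates but one. We claim that for large $k$ the points of $A^k$ can be colored with two colors so that each point is the only one of its color on some line.

Color the points uniformly and independently. The $k$ lines through a point meet only in that point, so the point fails the requirement with probability $\rho=(1-2^{-(N-1)})^k$. This event depends only on the colors within Hamming distance one. It is therefore mutually independent of all but at most $(kN)^2$ of the other failure events. By the symmetric local lemma (see [AS16]), all failures can be avoided if $3\rho((kN)^2+1)\le1$. That holds for large $k$, which proves the claim.

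Alice sends the color of $x$. If it differs from the color of $y$, then $x\neq y$, and Bob eliminates $1^k$. Otherwise he takes a direction $i$ in which $y$ is the only point of its color on its line. Then $x$ cannot differ from $y$ in coordinate $i$ alone, so he eliminates the vector whose only zero is in position $i$. ❑

We close with two open issues. First, is any dependence on $k$ needed in Corollary 4.2 under the usual output convention? Theorem 5.1 removes it at the price of a constant factor, and Theorem 6.2 shows that it is needed when only Bob learns the vector. Second, is $D(f)\le S(f)+O(1)$ for every total $f$? Corollary 4.3 gives this for functions of maximal complexity, but in general it leaves room for a selector to save logarithmically many bits.
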